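\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Nl}{N_{\mathrm{loc}}}
\newcommand{\Ng}{N_{\mathrm{glob}}}
\DeclareMathOperator{\Gal}{Gal}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\title{Hesse cubics and the Hasse principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the smooth plane cubics $ax^3+by^3+cz^3+dxyz=0$ whose coefficients are integers of absolute value at most $H$. We prove that $H^4(\log H)^{-1/3+o(1)}$ of them have a point over every completion of $\Q$, while only $O(H^4(\log H)^{-0.51})$ have a rational point. Thus $100\%$ of the locally soluble curves of this family violate the Hasse principle. The proof is unconditional.
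\end{abstract}

\maketitle

\section{Introduction}

By a Hesse cubic we mean a plane curve $C/\Q$ with equation
\begin{equation}\label{eq:C}
ax^3+by^3+cz^3+dxyz=0,
\end{equation}
where $a,b,c,d$ are integers. We shall always write
$$m=abc\quad\text{and}\quad G=d^3+27m.$$
The curve is smooth exactly when $mG\neq0$. Having odd degree, it has real points. It is called locally soluble if $C(\Q_\ell)\neq\emptyset$ for every prime $\ell$, and it violates the Hasse principle if, in addition, it has no rational point.

These equations were studied by Hurwitz \cite{Hurwitz}. They include Selmer's counterexample to the Hasse principle, for which $(a,b,c,d)=(3,4,5,0)$ \cite{Selmer}. The problem of how often the principle fails in a given family is surveyed in \cite{Browning}, and we settle it here for the family \eqref{eq:C}. Among the quadruples of $[-H,H]^4$ with $mG\ne0$, let $\Nl(H)$ count those for which $C$ is locally soluble, and $\Ng(H)$ those for which $C(\Q)\neq\emptyset$.

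\begin{theorem}\label{T:1}
Put $\delta=\frac{2\log2}{\log3}-\frac34=0.5118\ldots$ As $H\to\infty$, we have, for every $\varepsilon>0$,
$$\Nl(H)=H^4(\log H)^{-1/3+o(1)}\quad\text{and}\quad \Ng(H)\ll_\varepsilon H^4(\log H)^{-\delta+\varepsilon}.$$
In particular, all but a proportion $O((\log H)^{-1/6})$ of the locally soluble smooth Hesse cubics violate the Hasse principle.
\end{theorem}

The family of all plane cubics behaves differently. Bhargava proved that a positive proportion of its members violate the Hasse principle, and that a positive proportion have a rational point \cite{Bhargava}. For diagonal plane curves of degree at least $6$, Dietmann and Marmon deduced from the $abc$ conjecture that the principle almost always fails \cite{DM}.

The upper bound for $\Nl(H)$ is an instance of the sieve bound of Loughran and Smeets \cite{LS}. For rational points, the closest result is due to Bhargava and Ho \cite{BH}. The Jacobian of $C$ is isogenous to a curve with a rational point of order $3$, depending only on $(m,d)$, and they show that the $2$-Selmer group of such curves has bounded average size. This does not suffice here, because most locally soluble cubics lie above a set of pairs $(m,d)$ whose density is a negative power of $\log H$. I know of no earlier proof that even a positive proportion of the locally soluble curves counted above violate the Hasse principle.

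The main step is to show that, for given $(m,d)$, very few factorisations $m=abc$ lead to a curve with a rational point (Theorem~\ref{T:2}). They are controlled by the kernel of a bilinear form (Proposition~\ref{P:1}). When one prime factor of $G$ varies, the values of this form are those of Hecke characters of composita of pure cubic fields, and this forces the kernel to be small (Proposition~\ref{P:2}). The lower bound for $\Nl(H)$ uses the circle method (Proposition~\ref{P:3}, in the Appendix).

The form is a R\'edei-type symbol. It plays the role of the Cassels--Tate pairing for a $3$-isogeny (see \cite{Cassels}, \cite{vBF}), though we shall not need to compare the two. The idea of governing such pairings by Frobenius elements, in order to obtain statistics, is found in the work of Smith \cite{Smith} and of Koymans and Smith \cite{KS} on twist families. The passage from Theorem~\ref{T:2} to Theorem~\ref{T:1} adapts Erd\H{o}s's argument for the multiplication table (see \cite{Kouk}).

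From now on $H$ is a large integer, and
$$L=\log\log H,\qquad J=\lfloor L^2\rfloor,\qquad H_1=H^{1/L^{10}},\qquad H_2=H^{1/L^2}.$$
Thus $H_1^J\le H^{1/L^8}$. A quantity is called \emph{negligible} if it is $O_A((\log H)^{-A})$ for every $A$. We write $e(t)=e^{2\pi it}$, and $\omega,\tau_3,\varphi$ have their usual meaning.

\section{Local conditions}

\begin{lemma}\label{L:1}
Let $\ell$ be a prime.
\begin{itemize}
\item[1)] If $\ell\nmid G$, then $C(\Q_\ell)\neq\emptyset$.
\item[2)] If $\ell\mid G$ and $\ell\nmid d$, then $\ell\nmid 3m$, and $C(\Q_\ell)\neq\emptyset$ if and only if $a^2b$ is a cube modulo $\ell$. This always holds if $\ell\equiv2\pmod3$.
\end{itemize}
\end{lemma}

\begin{proof}
1) If $\ell\nmid m$, the reduction of $C$ is a smooth cubic. It has a point over $\F_\ell$, which lifts. If $\ell$ divides $m$, say $\ell\mid a$, then $\ell\nmid d$, and $[-(b+c)/d,1,1]$ is a smooth point of the reduction.

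2) The first assertion follows from $G=d^3+27m$. Put $s=b/a$, which equals $a^2b$ up to a cube. If $s$ is a cube modulo $\ell$, there is an $\ell$-adic point with $z=0$. Otherwise put $z'=-dz/(3b)$. Modulo $\ell$, the equation becomes
$$x^3+sy^3+s^2z'^3-3sxyz'=0.$$
The left side is the norm form of the cubic extension $\F_\ell(s^{1/3})$, so it has no non-trivial zero.
\end{proof}

The next lemma is a form of the Kubilius model. We shall use it together with the estimates
$$\sum_{p\le H_1}\frac1p=L-10\log L+O(1),\qquad \sum_{p\le H_1,\ p\equiv1\ (3)}\frac1p=\frac L2-5\log L+O(1).$$

\begin{lemma}\label{L:2}
Fix $s,h\geq1$. Let $\Omega\subset\Z^s$ be a product of intervals, each containing at least $H$ integers. For each prime $p\le H_1$, let $t_p:(\Z/p^2\Z)^s\to\{0,\dots,h\}$ be a map which is non-zero on a proportion at most $h/p$ of its domain. Consider any condition on the sequence $(t_p)_{p\le H_1}$. Its probability on $\Omega$ differs by a negligible amount, uniformly in the condition, from its probability in the \emph{model} where the residues modulo the various $p^2$ are independent and uniform. In both spaces, the probability that at least $J$ of the $t_p$ are non-zero is negligible.
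\end{lemma}

\begin{proof}
For a condition involving at most $2J$ primes, the two probabilities differ by $O(H_1^{4J}/H)$. We shall use $H_1^{O(J)}=H^{o(1)}$ such conditions, so these errors are negligible in total. The last assertion follows, since $(hL)^J/J!$ is negligible.

Now fix a sequence of values whose support $S$ has fewer than $J$ elements. Detect the vanishing of the $t_p$ outside $S$ by inclusion--exclusion over sets $T$ of primes, keeping those with $|T|<J$. By the Bonferroni inequalities, the error is at most the sum of the terms with $|T|=J$. Summed over all the sequences, it is, in either space and up to the errors above, at most
$$\sum_S\sum_{|T|=J}\ \prod_{p\in S\sqcup T}\frac hp\le e^{hL}\,\frac{(hL)^J}{J!}.$$
This is negligible.
\end{proof}

\section{Rational points and a reciprocity law}

Let $\overline\Q$ be the algebraic closure of $\Q$ in $\mathbb C$. Put $\Gamma=\Gal(\overline\Q/\Q)$ and $\Gamma_K=\Gal(\overline\Q/K)$. Galois modules are written additively. We use the equivariant pairing $\mu_3\times\mu_3\to\Z/3\Z$ that sends $(\zeta,\zeta)$ to $1$ for $\zeta\neq1$.

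For $t\in\Q^*$ and a power $N$ of $3$, let $\kappa_{N,t}:\Gamma\to\mu_N$ be the Kummer cocycle defined by the \emph{real} $N$-th root of $t$. We have $\kappa_{N,tt'}=\kappa_{N,t}+\kappa_{N,t'}$. A class $\xi\in\Q^*/\Q^{*3}$ is identified with the cocycle $\kappa_{3,\xi}$. By local class field theory, a character of a decomposition group at $\ell$ is viewed as a character of $\Q_\ell^*$.

\subsection{The form $B$}

A triple $(n,G,d)$ is called \emph{admissible} if the following two conditions hold.
\begin{itemize}
\item[1)] The integer $n\geq1$ is squarefree, $G$ is a non-zero integer, and $\gcd(n,3G)=1$.
\item[2)] The residue class $d$ modulo $n$ satisfies $d^3\equiv G\pmod n$.
\end{itemize}
Let $V_n\subset\Q^*/\Q^{*3}$ be generated by the primes dividing $n$. Let $W(n,G)$ be the subgroup of the elements of $V_n$ that are cubes in $\Q_\ell$ for every prime $\ell\mid3G$.

Let $\xi,\eta\in W(n,G)$, and let $K$ be the field generated by their real cube roots. By a theorem of Tate, $H^2(\Gamma,\Q/\Z)=0$ (\cite{Serre}, \S6, Theorem 4). Hence there is a continuous map $\gamma:\Gamma\to\Q_3/\Z_3\subset\Q/\Z$ such that
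\begin{equation}\label{eq:gamma}
\gamma(\sigma)+\gamma(\tau)-\gamma(\sigma\tau)=\tfrac13(\xi\cup\eta)(\sigma,\tau).
\end{equation}
The map $\psi=3\gamma$ is a character of $\Gamma$. The right side of \eqref{eq:gamma} vanishes if $\sigma$ or $\tau$ lies in $\Gamma_K$. So $\gamma$ restricts to a character of $\Gamma_K$, and on computing $\gamma(\tau\sigma)$ in two ways we find
\begin{equation}\label{eq:conj}
\gamma(\tau\sigma\tau^{-1})=\gamma(\sigma)\quad\text{whenever $\sigma$ and $\tau\sigma\tau^{-1}$ lie in $\Gamma_K$.}
\end{equation}
If $\xi$ and $\eta$ are cubes in $\Q_\ell$, then $K$ embeds in $\Q_\ell$, so $\Gamma_K$ contains a decomposition group at $\ell$. The restriction of $\gamma$ to this group is a character $\gamma_\ell$ of $\Q_\ell^*$. By \eqref{eq:conj}, it does not depend on the group chosen.

We say that $\gamma$ is \emph{normalised} if it vanishes on the inertia groups at all $\ell\nmid3n$ and if $\gamma_3$ is unramified. This can always be arranged. Indeed, an inertia group at $\ell\nmid3n$ lies in $\Gamma_K$. The restriction of $\gamma$ to it is invariant under the decomposition group by \eqref{eq:conj}, so it is a character of $\Z_\ell^*$, trivial for almost all $\ell$. It suffices to subtract from $\gamma$ the Dirichlet character with these components and with component $\gamma_3|_{\Z_3^*}$ at $3$.

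For normalised $\gamma$, put
\begin{equation}\label{eq:B}
B(\xi,\eta)=\sum_{\ell\mid3G}\gamma_\ell(G)+\sum_{p\mid n}\psi_p(d)\in\Q/\Z,
\end{equation}
where $\psi_p$ is the component of $\psi$ at $p$. It has $3$-power order, hence is tame, so $\psi_p(d)$ makes sense.

\begin{lemma}\label{L:3}
The value \eqref{eq:B} is independent of the normalised $\gamma$, and $B$ is bilinear on $W(n,G)$.
\end{lemma}

\begin{proof}
Two choices differ by a character $\chi$ of $\Gamma$ of $3$-power order, unramified outside $n$. For $p\mid n$ we have $3\chi_p(d)=\chi_p(G)$. The two values therefore differ by the sum of the $\chi_v(G)$ over all places $v$, which is zero by Artin reciprocity. If $\gamma$ and $\gamma'$ are normalised for $(\xi,\eta)$ and $(\xi,\eta')$, then $\gamma+\gamma'$ is normalised for $(\xi,\eta\eta')$. Computing the $\gamma_\ell$ on decomposition groups that fix the real cube roots of all of $W(n,G)$, we get linearity in $\eta$. The same argument applies to $\xi$.
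\end{proof}

We denote by $R(n,G,d)$ the left kernel of $B$.

\subsection{Descent}

Let $m,d$ be integers, with $G=d^3+27m$ and $mdG\neq0$. The elliptic curve
$$E:\ v^2+duv-mv=u^3$$
has discriminant $-m^3G$, and $T=(0,0)$ has order $3$. The Weil pairing with $T$ gives a surjection $\pi:E[3]\to\mu_3$ with kernel $\langle T\rangle$. Let $M$ be the image of
$$E(\Q)\longrightarrow H^1(\Gamma,E[3])\xrightarrow{\ \pi\ }H^1(\Gamma,\mu_3)=\Q^*/\Q^{*3}.$$
The group $M$ contains the class of $v$ for every rational point $(u,v)$ with $v\neq0$ (\cite{Silverman}, Chapter X, Theorem 1.1 and Exercise 10.1). In particular it contains $m$.

\begin{lemma}\label{L:4}
If $abc=m$ and $C(\Q)\neq\emptyset$, then $a^2b\in M$.
\end{lemma}

\begin{proof}
Let $[x,y,z]\in C(\Q)$. If $xz\neq0$, the point $(-abxy/z^2,-a^2bx^3/z^3)$ lies on $E$. If $z=0$, then $a^2b$ is a cube. If $x=0$, then $a^2b$ equals $m^2$ up to a cube.
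\end{proof}

\begin{proposition}\label{P:1}
Suppose that $G$ is not a cube. Let $n\ge1$ be a squarefree divisor of $m$, prime to $3d$. Then $(n,G,d)$ is admissible, and
$$M\cap W(n,G)\subset R(n,G,d).$$
\end{proposition}

\begin{proof}
Admissibility is clear. The $3$-division polynomial of $E$ is $u(3u^3+d^2u^2-3dmu+3m^2)$. Its non-zero roots are
\begin{equation}\label{eq:roots}
\frac{3m}{d-\theta}=-\frac{d^2+d\theta+\theta^2}{9},\qquad\text{where }\theta^3=G.
\end{equation}
Let $A_\theta$ be the corresponding subgroup of order $3$. Let $\rho_\theta:E[3]\to\Z/3\Z$ be the homomorphism with kernel $A_\theta$ and $\rho_\theta(T)=1$. We have $\rho_{\sigma\theta}(\sigma Q)=\rho_\theta(Q)$ for $\sigma\in\Gamma$.

Take now for $\theta$ the real cube root. The three maps $\rho_{\zeta\theta}-\rho_\theta$, for $\zeta\in\mu_3$, are distinct and factor through $\pi$. So, up to a sign independent of $\zeta$, the map $\rho_{\zeta\theta}-\rho_\theta$ sends $Q$ to the pairing of $\zeta$ with $\pi(Q)$.

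Let $\xi\in M\cap W(n,G)$ and $\eta\in W(n,G)$. Choose $P\in E(\Q)$ with image $\xi$. As $\pi$ is onto, we can choose $Q$ with $3Q=P$ so that $f(\sigma)=\sigma Q-Q$ satisfies $\pi\circ f=\xi$ as cocycles. The coboundary of the cochain $\rho_\theta\circ f$ takes at $(\sigma,\tau)$ the value $(\rho_{\sigma\theta}-\rho_\theta)(\sigma f(\tau))$. Hence, for a suitable sign, $\alpha=\pm\rho_\theta\circ f$ satisfies
$$\partial\alpha=\kappa_{3,G}\cup\xi.$$

Let $\gamma$ be normalised for $(\xi,\eta)$, and let $N\geq3$ be a power of $3$ that kills it. Pair $\mu_N$ with $\frac1N\Z/\Z$ by $(\zeta,i/N)\mapsto\zeta^i$. By \eqref{eq:gamma}, the coboundary of $\kappa_{N,G}\cup\gamma$ is $-\kappa_{3,G}\cup\xi\cup\eta$. Therefore
$$\beta=\alpha\cup\eta+\kappa_{N,G}\cup\gamma$$
is a $2$-cocycle with values in $\mu_N$, and its local invariants add up to zero. The one at infinity vanishes since $N$ is odd. Each of the others may be computed on any decomposition group $D$ at the prime $\ell$ concerned. Recall that, for a local character $\chi$, the invariant of $\kappa_{N,t}\cup\chi$ is $\chi(t)$, up to a universal sign which we ignore.

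\smallskip
Suppose $\ell\mid3G$. Choose $D\subset\Gamma_K$. Then $\eta$ vanishes on $D$, and the invariant is $\gamma_\ell(G)$.

\smallskip
Suppose $\ell\nmid3mG$. The curve $E$ has good reduction, and all four cochains factor through the unramified quotient $\widehat\Z$ of $D$. The invariant is zero.

\smallskip
Suppose $\ell\mid m$ and $\ell\nmid3G$. Then $\ell\nmid d$, and $t=G/d^3$ has an $N$-th root in $1+\ell\Z_\ell$. Since $t$ is not a cube, $X^N-t$ is irreducible over $\Q$. We may thus embed $\overline\Q$ in $\overline\Q_\ell$ so that the real root goes to this $\ell$-adic root. On the corresponding group $D$ we have $\kappa_{N,G}=3\kappa_{N,d}$. Moreover $\theta\in\Z_\ell$ and $\theta\equiv d\pmod\ell$.

The reduction of $E$ is $v^2+duv=u^3$, with a split node at $(0,0)$, so $E$ is a Tate curve over $\Q_\ell$. The number \eqref{eq:roots} is a unit, so the points of $A_\theta$ have non-singular reduction. Hence $A_\theta$ is the image of $\mu_3$ under the Tate uniformisation. The point $P$ comes from $\Q_\ell^*$, so the class of $f|_D$ comes from $H^1(D,A_\theta)$. It follows that the homomorphism $\alpha|_D$ is zero. Thus $\beta|_D=\kappa_{N,d}\cup\psi$, and the invariant is $\psi_\ell(d)$. It vanishes unless $\ell\mid n$.

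\smallskip
Adding these invariants gives $B(\xi,\eta)=0$.
\end{proof}

\section{Varying a prime factor of $G$}

\subsection{The size of the kernel}

We shall use the prime ideal theorem in the following form (\cite{IK}, Theorems 5.13 and 5.35). Let $K$ be a number field of bounded degree, and $\lambda$ a Hecke character of $K$ of finite order with $\lambda^2\neq1$. Let $q$ be the product of $|\mathrm{disc}\,K|$ and the norm of the modulus of $\lambda$. Then, for $t\geq2$,
\begin{equation}\label{eq:PIT}
\sum_{N\mathfrak r\le t}\lambda(\mathfrak r)\log N\mathfrak r\ll t(\log qt)^4\exp\Big(-\frac{c_0\log t}{\sqrt{\log t}+\log q}\Big),
\end{equation}
where $\mathfrak r$ runs over prime ideals, and the constants depend only on the degree.

\begin{proposition}\label{P:2}
Fix an integer $j\geq1$. Let $n$ be a product of at most $J$ distinct primes $p\le H_1$, all different from $3$. Let $k\neq0$ be prime to $n$, and suppose that $X=28H^3/|k|$ is at least $H_2$. Then
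$$\sum_r\ \sum_{\substack{d\bmod n\\ d^3\equiv kr}}|R(n,kr,d)|^j\ll_j X,$$
where $r$ runs over the primes of $(H_2,X]$ not dividing $k$.
\end{proposition}

\begin{proof}
Put $W=W(n,k)$ and $W_r=W(n,kr)$. The index of $W_r$ in $W$ is $1$ or $3$, and $|W|\le3^J$. By Lemma~\ref{L:3} and orthogonality,
\begin{equation}\label{eq:orth}
|R(n,kr,d)|^j\le\frac{3^j}{|W|^j}\sum_{(\xi_i,\eta_i)\in W_r^{2j}}e\Big(\sum_{i=1}^jB(\xi_i,\eta_i)\Big).
\end{equation}
We sum over $r$ and $d$, and estimate the contribution of each tuple $(\xi_i,\eta_i)\in W^{2j}$.

Suppose first that $\sum\xi_i\wedge\eta_i=0$ in $\bigwedge^2W$. Such a tuple is a linear map from the dual of $W$ to the symplectic space $\F_3^{2j}$ with isotropic image. This image lies in one of $O_j(1)$ subspaces of dimension $j$, so there are $O_j(|W|^j)$ such tuples. There are at most $n(X/n+1)\le2X$ pairs $(r,d)$. The total contribution is $O_j(X)$.

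Suppose now that $\sum\xi_i\wedge\eta_i\neq0$. Choose a normalised cochain for each $(\xi_i,\eta_i)$. This choice does not involve $r$ or $d$. Let $\gamma$ be their sum, and $K$ the field generated by the real cube roots of all the $\xi_i$ and $\eta_i$. The tuple lies in $W_r^{2j}$ if and only if $K$ has a prime of degree one above $r$. In that case, since the characters $\gamma_\ell$ are unramified, \eqref{eq:B} gives
$$e\Big(\sum_iB(\xi_i,\eta_i)\Big)=e\Big(\sum_{\ell\mid3k}\gamma_\ell(k)\Big)\,e(\gamma_r(r))\,\Psi(d),$$
where $\Psi$ is a Dirichlet character modulo $n$ that does not depend on $r$. We have
$$\sum_{d^3\equiv kr}\Psi(d)=\sum_{\chi^3=\Psi}\chi(kr),$$
where $\chi$ runs over at most $3^J$ characters modulo $n$. When $K$ has a prime of degree one above $r$, it has $[K:\Q]$ of them if $r\equiv1\pmod3$, and exactly one if $r\equiv2\pmod3$. The contribution of our tuple is therefore a combination, with bounded coefficients, of $O(3^J)$ sums $\sum\lambda(\mathfrak r)$. Here $\mathfrak r$ runs over the primes of degree one of $K$ with $H_2<N\mathfrak r\le X$ and $N\mathfrak r\nmid k$. The character $\lambda$ is the Hecke character attached to the restriction of $e(\gamma)\chi'$ to $\Gamma_K$, for some Dirichlet character $\chi'$ modulo $3n$.

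Let us check that $\lambda^2\neq1$. If $\sigma,\tau$ fix $\mu_3$, their commutator lies in $\Gamma_K$, and \eqref{eq:gamma} gives
$$\gamma([\sigma,\tau])=\gamma(\sigma\tau)-\gamma(\tau\sigma)=\tfrac13\sum_i\big(\xi_i(\tau)\eta_i(\sigma)-\xi_i(\sigma)\eta_i(\tau)\big).$$
By Kummer theory and our assumption on the tuple, this is non-zero for some $\sigma,\tau$. Since $\chi'$ is trivial on commutators, $\lambda$ takes a value of order $3$.

Next we bound the conductor. The field $K$ has degree at most $3^{2j}$ and is unramified outside $3n$. The character $\gamma|_{\Gamma_K}$ is unramified outside $3n$, and tame above $n$. It is also unramified above $3$. Indeed, $\Gamma_K$ contains an inertia group of $\Gamma$ at $3$ on which $\gamma$ vanishes, every inertia element at $3$ is conjugate to an element of this group, and \eqref{eq:conj} applies. Consequently, in \eqref{eq:PIT}, we have $\log q\ll_j\log3n\ll(\log H)/L^8$.

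For $H_2\le t\le X$ we have $\log t\geq(\log H)/L^2$. Partial summation then gives $\sum\lambda(\mathfrak r)\ll_j Xe^{-L^5}$, since the primes of higher degree and those dividing $k$ contribute $O_j(\sqrt X+\log H)$. By \eqref{eq:orth}, the tuples of the second kind contribute in all $O_j(3^{(j+1)J}Xe^{-L^5})$, which is $O_j(X)$.
\end{proof}

\subsection{The number of soluble factorisations}

Let $\mathcal A$ be the set of pairs of integers $(m,d)$ with $|m|\le H^3$, $|d|\le H$ and $mdG\neq0$. For such a pair, let $\nu(m,d)$ be the number of $(a,b,c)\in\Z^3$ with $abc=m$ and $C(\Q)\neq\emptyset$.

\begin{theorem}\label{T:2}
For every integer $j\geq1$ and every $\varepsilon>0$, we have
$$\sum_{(m,d)\in\mathcal A}\nu(m,d)^j\ll_{j,\varepsilon}H^4(\log H)^\varepsilon.$$
\end{theorem}

\begin{proof}
Let $n=n(m,d)$ be the product of the primes $p\le H_1$ that divide $m$ exactly once and do not divide $3d$. Call $(m,d)$ \emph{good} if $\omega(n)\le J$ and some prime $r>H_2$ divides $G$ exactly once.

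The other pairs form a negligible proportion of $\mathcal A$. For the condition on $\omega(n)$, this follows from Lemma~\ref{L:2}. For the second condition, fix $d$, so that $m\mapsto G$ is injective with $|G|\le28H^3$. In this range, $O(H^3e^{-L^2})$ integers have no prime factor above $H_2$ (\cite{Tenenbaum}, Theorem III.5.1), and $O(H^3/H_2)$ are divisible by the square of such a prime. Now $\nu\le4\tau_3(|m|)$, and the moments of $\tau_3$ are bounded by powers of $\log H$. By the Cauchy--Schwarz inequality, the pairs that are not good contribute $O_j(H^4)$.

Let $(m,d)$ be good, and put $R=R(n,G,d)$. We claim that
\begin{equation}\label{eq:nu}
\nu(m,d)\le36\,w\,|R|,\qquad\text{where }w=\tau_3(|m|/n)\,9^{\omega(\gcd(m,d))}.
\end{equation}
Sort the soluble triples according to the parts of $a,b,c$ prime to $n$, signs included, and to the class of $a^2b$ in $\Q_\ell^*/\Q_\ell^{*3}$ for each $\ell\mid3\gcd(m,d)$. There are at most $36w$ sorts. For two triples of the same sort, the quotient $\xi$ of the two values of $a^2b$ lies in $V_n$. It is a cube in $\Q_\ell$ for $\ell\mid3\gcd(m,d)$ by construction, and for the other $\ell\mid G$ by Lemma~\ref{L:1}. It lies in $M$ by Lemma~\ref{L:4}. As $G$ is not a cube, Proposition~\ref{P:1} gives $\xi\in R$. Finally, within a sort, the class of $a^2b$ determines the triple, because its valuation at $p\mid n$ is $2$, $1$ or $0$ according as $p$ divides $a$, $b$ or $c$. This proves \eqref{eq:nu}.

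For fixed $d$, the function $w$ is multiplicative in $|m|$ and equals $1$ at the primes $p\le H_1$ not dividing $3d$. By Shiu's bound for sums of multiplicative functions \cite{Shiu}, the sum of $w^{2j}$ over $m$ is $\ll_j H^3(L|d|/\varphi(|d|))^{O_j(1)}$. Hence
\begin{equation}\label{eq:w}
\sum_{\mathcal A}w^{2j}\ll_j H^4L^{O_j(1)}.
\end{equation}

Write $G=kr$ for a good pair. The pair is determined by $k$, $r$ and $d$, and a class modulo $n$ contains at most $3H/n$ values of $d$. Proposition~\ref{P:2} therefore gives, for every integer $i\geq1$,
$$\sum_{\text{good}}|R|^i\ll_i\sum_{n\le H}\ \sum_{0<|k|\le28H^3}\frac Hn\cdot\frac{H^3}{|k|}\ll H^4(\log H)^2.$$
The power of $\log H$ does not depend on $i$. For $i\geq2j$, H\"older's inequality yields
$$\sum_{\text{good}}|R|^{2j}\ll_i H^4(\log H)^{4j/i}.$$
Taking $i$ large, we conclude by \eqref{eq:nu}, \eqref{eq:w} and the Cauchy--Schwarz inequality.
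\end{proof}

\begin{remark}
The factorisation $(1,1,m)$ always gives a curve with a rational point, so Theorem~\ref{T:2} is optimal up to the factor $(\log H)^\varepsilon$. By comparison, the number of all factorisations has mean of order $(\log H)^2$.
\end{remark}

\section{Estimates for $\Ng$ and $\Nl$ -- End of the proof}

\subsection{Locally soluble curves}

Say that a quadruple is \emph{regular} at a prime $p\neq3$ if either $p\nmid G$, or else $p$ divides $G$ exactly once, $p\nmid d$, and $a^2b$ is a cube modulo $p$. Say that it is \emph{obstructed} at $p$ if $p\mid G$, $p\nmid d$, and $a^2b$ is not a cube modulo $p$.

If $a,b,d$ are units at $p$, then $G$ is uniformly distributed modulo $p^2$ as $c$ varies. The event that $p$ divides both $G$ and $abd$ has probability $O(p^{-2})$. Put $\epsilon_p=1$ if $p\equiv1\pmod3$, and $\epsilon_p=0$ otherwise. In the model of Lemma~\ref{L:2}, a quadruple is th obstructed at $p$ with probability $2\epsilon_p/(3p)+O(p^{-2})$. It is regular at $p$ with probability $1-2\epsilon_p/(3p)+O(p^{-2})$, which is non-zero. Lemmas~\ref{L:1} and~\ref{L:2} give at once
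$$\Nl(H)\ll H^4(\log H_1)^{-1/3}.$$

For the lower bound, let $\Pi$ be the product of the primes $p\le H_1$. Put $\Lambda(r)=\log r$ if $r$ is prime, and $\Lambda^\sharp(r)=\Pi/\varphi(\Pi)$ if $r$ is prime to $\Pi$, both functions being zero otherwise. Let $\mathcal K$ be the set of divisors $k$ of $\Pi/3$ with $\omega(k)\le J$. For an arithmetic function $F$, put
$$\Sigma(F)=\sum_{k\in\mathcal K}\ \sum_{(a,b,c,d)}F(G/k),$$
where the inner sum is over the quadruples of $[1,H]^4$ such that
$$k\mid G,\qquad\gcd(k,d)=1,\qquad a^2b\text{ is a cube modulo }k,\qquad G/k\equiv2\pmod3.$$

Consider the quadruples that are regular at every $p\mid\Pi/3$, for which $k=\gcd(G,\Pi/3)$ lies in $\mathcal K$, and for which $G\equiv2k\pmod3$. Each contributes $\Pi/\varphi(\Pi)\gg\log H_1$ to $\Sigma(\Lambda^\sharp)$. In the model, the class of $G$ modulo $3$ is uniform and independent of the other conditions. By Lemma~\ref{L:2},
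$$\Sigma(\Lambda^\sharp)\gg H^4(\log H_1)^{2/3}.$$
Now apply Proposition~\ref{P:3} to each $k\in\mathcal K$ and each class of $d$ modulo $k$. Since $\sum_{k\in\mathcal K}1/k\ll\log H$, the quantity $H^{-4}\,\Sigma(\Lambda-\Lambda^\sharp)$ is negligible. So $\Sigma(\Lambda)$ satisfies the same lower bound.

A quadruple contributes at most $\log G\ll\log H$ to $\Sigma(\Lambda)$. If it contributes, then $G=kr$ with $r$ a prime congruent to $2$ modulo $3$. By Lemma~\ref{L:1} it is locally soluble, unless perhaps $r\mid d$. In that case $G\le H^2$, which leaves $O(H^3)$ quadruples. We obtain
\begin{equation}\label{eq:Nloc}
H^4(\log H)^{-1/3}L^{-7}\ll\Nl(H)\ll H^4(\log H)^{-1/3}L^{4}.
\end{equation}

\subsection{End of the proof}

It remains to bound $\Ng(H)$. We may discard the $O(H^3)$ quadruples with $d=0$. For $p\le H_1$, put
$$Z_p=\begin{cases}1&\text{if }p\mid m,\\-1&\text{if }p\nmid m,\ p\mid G\text{ and }p\equiv1\pmod3,\\0&\text{otherwise.}\end{cases}$$
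The sum $Z=\sum Z_p$ depends only on $(m,d)$. Put $Z_0=2L/\log3$.

We first count the locally soluble quadruples with $Z\le Z_0$. In the model for $(a,b,c,d)$, let $Y_p=0$ if the quadruple is obstructed at $p$, and $Y_p=(2/3)^{Z_p}$ otherwise. Up to $O(p^{-2})$, the event $Z_p=1$ has probability $3/p$, and the event $Z_p=-1$ has probability $\epsilon_p/p$, a third of which is unobstructed. The mean of $Y_p$ is thus
$$1-\frac1p-\frac{\epsilon_p}{2p}+O(p^{-2}).$$
If $Z\le Z_0$ and there is no obstruction, then $\prod Y_p\geq(2/3)^{Z_0}$. By Markov's inequality in the model, followed by Lemma~\ref{L:2}, the number of these quadruples is
$$\ll H^4(3/2)^{Z_0}(\log H_1)^{-5/4}\ll H^4(\log H)^{-\delta}L^{13}.$$

We next count the pairs $(m,d)\in\mathcal A$ with $Z>Z_0$. In the model for $(m,d)$, the event $Z_p=1$ has probability $1/p$, and the mean of $2^{Z_p}$ is
$$1+\frac1p-\frac{\epsilon_p}{2p}+O(p^{-2}).$$
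In the same way, the number of these pairs is
$$\ll H^4\,2^{-Z_0}(\log H_1)^{3/4}\le H^4(\log H)^{-\delta}.$$
By H\"older's inequality and Theorem~\ref{T:2}, the sum of $\nu(m,d)$ over them is
$$\ll_jH^4(\log H)^{-\delta(1-1/j)+1/j}$$
for every $j$. This sum bounds the number of quadruples with $Z>Z_0$ and $C(\Q)\neq\emptyset$. Taking $j$ large gives the stated estimate for $\Ng(H)$. Together with \eqref{eq:Nloc} and the inequality $\delta-\frac13>\frac16$, this proves Theorem~\ref{T:1}.

\section{Appendix}

We prove here the comparison between $\Lambda$ and $\Lambda^\sharp$ used in \eqref{eq:Nloc}. Replacing the primes by integers free of small prime factors is a standard device (see for instance \cite{TT}). Put $\Delta(r)=\Lambda(r)-\Lambda^\sharp(r)$ if $r\equiv2\pmod3$, and $\Delta(r)=0$ otherwise.

\begin{proposition}\label{P:3}
Let $1\le d_0\le k\le H_1^J$, with $\gcd(k,3d_0)=1$. Let $\mathcal T$ be any set of triples $(a,b,c)\in[1,H]^3$ such that $k\mid d_0^3+27abc$. Then, for every $A>0$,
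$$\sum_{(a,b,c)\in\mathcal T}\ \sum_{\substack{1\le d\le H\\ d\equiv d_0\ (k)}}\Delta\Big(\frac{d^3+27abc}k\Big)\ll_A\frac{H^4}{k^2(\log H)^A}.$$
\end{proposition}

\begin{proof}
Put $X=28H^3/k$ and $U=H/k$. Writing $d=d_0+ks$, we see that the sum equals $\int_0^1f(\alpha)T(\alpha)D(-\alpha)\,\mathrm d\alpha$, where
$$f(\alpha)=\sum_{0\le s\le(H-d_0)/k}e\big(\alpha(k^2s^3+3kd_0s^2+3d_0^2s)\big),$$
$$T(\alpha)=\sum_{\mathcal T}e\Big(\alpha\,\frac{d_0^3+27abc}k\Big),\qquad D(\alpha)=\sum_{r\le X}\Delta(r)e(\alpha r).$$
The product $abc$ lies in a single reduced class modulo $k$. Shiu's bound \cite{Shiu}, applied to $\tau_3$ and $\tau_3^2$ in this class, shows that $\sup|T|$ and $\int|T|^2$ are $\ll X(\log H)^8$. Clearly $\int|D|^2\ll X(\log H)^2$.

\smallskip
Let us check that $\sup|D|/X$ is negligible. The condition modulo $3$ is removed by translating $\alpha$ by multiples of $1/3$. By the Bonferroni inequalities, $\Lambda^\sharp(r)$ may be replaced by
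\begin{equation}\label{eq:brun}
\frac{\Pi}{\varphi(\Pi)}\sum_{t\mid\gcd(r,\Pi),\ \omega(t)<J}\mu(t),
\end{equation}
with a total error $O(X(\log H)L^J/J!)$. Let $Q=(\log H)^{A'}$ with $A'$ large. Choose coprime $h,q$ with $1\le q\le X/Q$ and $|q\alpha-h|\le Q/X$.

If $q>Q$, Vinogradov's estimate (\cite{Vaughan}, Theorem 3.1) bounds the sum of $\Lambda(r)e(\alpha r)$ by $O(XQ^{-1/2}(\log H)^4)$. By \cite{Vaughan}, Lemma 2.2, the corresponding sum for \eqref{eq:brun} is
$$\ll\log H\sum_{t\le H_1^J}\min\big(X/t,\|t\alpha\|^{-1}\big)\ll XQ^{-1}(\log H)^2.$$

If $q\le Q$, let $X'\le X$. Up to a negligible multiple of $X$, each of $\Lambda$ and $\Lambda^\sharp$ has sum $X'/\varphi(q)$ over the integers $r\le X'$ of a reduced class modulo $q$, and sum zero over those of another class. For $\Lambda$ this is the Siegel--Walfisz theorem. For $\Lambda^\sharp$, the prime factors of $q$ divide $\Pi$, and we apply the truncated inclusion--exclusion to the other primes. Partial summation costs a factor $O(Q)$. As $A'$ is arbitrary, the assertion on $D$ follows.

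\smallskip
Let $\mathfrak M$ be the set of $\alpha\in[0,1]$ with $|f(\alpha)|\geq U(\log H)^{-A-5}$. By the Cauchy--Schwarz inequality, the integral over the complement of $\mathfrak M$ is $O(UX(\log H)^{-A})$, which is of the required size.

We bound the measure of $\mathfrak M$ by Weyl's inequality, in the following form (\cite{GT}, Proposition 4.3). If a sum of $e(\alpha_3s^3+\alpha_2s^2+\alpha_1s)$ over the first $U+O(1)$ integers has modulus at least $\rho U$, with $0<\rho<1/2$, then there is a positive integer $q\ll\rho^{-O(1)}$ such that $\|q\alpha_i\|\ll\rho^{-O(1)}U^{-i}$ for each $i$. Thus there is $Q_1=(\log H)^{O_A(1)}$ such that each $\alpha\in\mathfrak M$ satisfies, for some $1\le q\le Q_1$,
$$\|qk^2\alpha\|\le Q_1U^{-3}\quad\text{and}\quad\|3qd_0^2\alpha\|\le Q_1U^{-1}.$$
Write $qk^2\alpha=h+\beta$, with $h\in\Z$ and $|\beta|\le Q_1U^{-3}$. Since $k=H^{o(1)}$, we get
$$\|3d_0^2h/k^2\|\le Q_1U^{-1}+3|\beta|<k^{-2}.$$
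Hence $k^2$ divides $3d_0^2h$, and so divides $h$. It follows that $\|q\alpha\|\le Q_1k^{-2}U^{-3}\ll Q_1/X$. The set $\mathfrak M$ therefore has measure $O(Q_1^2/X)$. The integral over it is
$$\ll Q_1^2\,U(\log H)^8\sup|D|,$$
a negligible multiple of $UX$. This proves the proposition.
\end{proof}

\end{document}
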